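\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\def\Oo{\mathcal{O}}
\def\Cc{\mathcal{C}}
\def\Ll{\mathcal{L}}
\def\Kk{\mathcal{K}}
\def\Bb{\mathcal{B}}
\def\Aa{\mathfrak{A}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ind}{ind}
\title{On the Classification of $C^*$-algebras Associated with Subshifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the Matsumoto algebras of real rank zero, for arbitrary subshifts and with arbitrary ideal lattices, are classified by a $K$-theoretic invariant which can be read off from the dimension group. The same theorem classifies the crossed products of all aperiodic homeomorphisms of the Cantor set.
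\end{abstract}

\section{Introduction}
Matsumoto \cite{M1} extended the Cuntz-Krieger construction to arbitrary subshifts $\Lambda$. Carlsen \cite{C1} showed that for sofic $\Lambda$ the resulting algebra $\Oo_\Lambda$ is again a Cuntz-Krieger algebra, so that it is determined by its $K$-theory through \cite{R1}, \cite{Re} and \cite{ERRS}. For other subshifts $\Oo_\Lambda$ may have infinitely many ideals, and both stably finite and purely infinite subquotients. The classification results known to us concern the strongly purely infinite algebras, where the invariant is ideal-related $KK$-theory (Kirchberg, see \cite{Ga}), and certain extensions, such as those coming from substitutions \cite{ERR}. The situation for crossed products of the Cantor set is similar. They have been classified for minimal \cite{GPS} and fiberwise essentially minimal \cite{He} homeomorphisms, and their structure has been studied when there are finitely many minimal sets \cite{BNS}.

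This raises the question whether $K$-theory determines $\Oo_\Lambda$ for a general subshift. We prove that it does whenever $\Oo_\Lambda$ has real rank zero (Theorem \ref{main}). We also characterize real rank zero dynamically; it holds, for instance, for every subshift without periodic points. The invariant is the groupoid of projections and homotopy classes of partial isometries, and we compute it from the dimension group. For minimal subshifts of entropy zero, and for crossed products of transitive aperiodic homeomorphisms, it reduces to the Murray-von Neumann semigroup. Algebras which do not have real rank zero are not treated.

The isomorphism will be obtained by lifting maps of invariants to $*$-homomorphisms in both directions and applying Elliott's intertwining argument. The main tool is a Rokhlin property, which we establish at periodic points by Berg's technique \cite{Be}, in the spirit of \cite{Ki}. The way we exploit it goes back to Herman and Ocneanu \cite{HO}, R{\o}rdam \cite{R2}, and Evans and Kishimoto \cite{EK}. The idea of keeping a two-term complex, and not only its kernel and cokernel, was used for purely infinite graph algebras in \cite{BM}.

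\section{Preliminaries and notation}
By a \emph{system} $(X,\sigma)$ we mean a local homeomorphism of a totally disconnected compact metric space. The \emph{orbit} of $x$ is the set of all $y$ such that $\sigma^kx=\sigma^ly$ for some $k,l\ge0$. We let $\Oo(X,\sigma)$ be the $C^*$-algebra of the Deaconu-Renault groupoid $\{(x,k-l,y)\mid\sigma^kx=\sigma^ly\}$. Fix a clopen partition $\Aa$ of $X$ such that $\sigma$ is injective on each $a\in\Aa$. Then $\Oo(X,\sigma)$ is generated by $C(X)$ and the indicator functions $S_a$ of the sets $\{(x,1,\sigma x)\mid x\in a\}$. For a word $\mu$ over $\Aa$ we write $S_\mu$ for the corresponding product and $[\mu]$ for the set of points whose itinerary begins with $\mu$. The fixed point algebra of the gauge action is represented faithfully on $\ell^2(X)$.

If $\sigma$ is a homeomorphism, then $\Oo(X,\sigma)=C(X)\rtimes\Z$. For a subshift $\Lambda$, with one-sided shift $X_\Lambda$, we use the definition of $\Oo_\Lambda$ in \cite{C2}. By \cite{BC}, $\Oo_\Lambda=\Oo(\widetilde X_\Lambda,\sigma)$ for a system $\widetilde X_\Lambda$, called the \emph{cover}, which factors onto $X_\Lambda$. The algebras of left-resolving $\lambda$-graph systems \cite{M2} are also algebras of systems.

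Define $\Ll$ on $C(X,\Z)$ by $(\Ll f)(x)=\sum_{\sigma y=x}f(y)$. The \emph{dimension group} of the system is the ordered group
\[D_\sigma=\varinjlim\,(C(X,\Z),\Ll),\]
with the automorphism $\delta$ induced by $\Ll$. The crossed product $F_\sigma$ of $\Oo(X,\sigma)$ by the gauge action is the $C^*$-algebra of the equivalence relation on $X\times\Z$ generated by $(x,m+1)\sim(\sigma x,m)$. It is an AF-algebra with $K_0(F_\sigma)=D_\sigma$. If $P_m$ is the indicator function of $X\times\{m\}$, then $F_\sigma$ is generated by the elements $fP_m$ and $S_aP_m=P_{m+1}S_a$. The dual automorphism $\alpha$ sends $xP_m$ to $xP_{m+1}$ for $x\in\Oo(X,\sigma)$, and it induces $\delta$. Takai duality gives
\begin{equation}\label{takai}
F_\sigma\rtimes_\alpha\Z\cong\Oo(X,\sigma)\otimes\Kk,
\end{equation}
and $P_0$ corresponds to the unit tensored with a minimal projection.

All AF-algebras are separable. In $F\rtimes_\alpha\Z$ we let $u$ be the unitary multiplier with $uxu^*=\alpha(x)$. The Murray-von Neumann semigroup of $B$ is denoted by $V(B)$, and $B_\infty=\ell^\infty(B)/c_0(B)$. For a $*$-homomorphism $\phi$ from an AF-algebra $F$ to $B$ we put
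\[\Cc(\phi)=\bigl(B_\infty\cap\phi(F)'\bigr)/\{b\mid b\phi(F)=\phi(F)b=0\}.\]
This is a unital $C^*$-algebra. We write $\Cc(F)=\Cc(\mathrm{id}_F)$.

Three known results will be used.

\begin{theorem}[Lin \cite{L1}, and Lemma 2.2 of \cite{L2}]\label{lin}
\mbox{}
\begin{itemize}
\item[a)] In a unital $C^*$-algebra of real rank zero, a unitary with trivial class in $K_1$ is a limit of unitaries with finite spectrum. It is therefore joined to $1$ by a $4$-Lipschitz path of unitaries parametrized by $[0,1]$.
\item[b)] The multiplier algebra of an AF-algebra has real rank zero.
\end{itemize}
\end{theorem}

\begin{lemma}[Krieger; Lemma 10.1.8 of \cite{LM}]\label{marker}
Given a finite alphabet and $L\ge2$, there are $R\ge L$ and a rule which decides from the word at positions $[i-R,i+R]$ of a sequence whether $i$ is \emph{marked}, with the following properties. Marked positions are at least $L$ apart. If no position in $(i-L,i+L)$ is marked, then the word at $[i-L,i+L]$ has a period less than $L$.
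\end{lemma}

\begin{lemma}[cf. \cite{Be}, \cite{Ki}]\label{berg}
Consider a Hilbert space with orthonormal basis $\xi_*$, $\xi_j$ ($j\in\Z$), and the unitary $\Gamma$ given by $\Gamma\xi_*=\xi_*$, $\Gamma\xi_j=\xi_{j+1}$. Given $L$, $H$ and $\varepsilon>0$, there is an orthonormal basis $(\eta_j)_{j\in\Z}$, with $\eta_j=\xi_j$ for $j\ll0$ and $\eta_j=\xi_{j-1}$ for $j\gg0$, such that the projections $E_l$ onto the span of $\{\eta_j\mid j\equiv l \bmod L\}$ satisfy
\[\|\Gamma^lE_0\Gamma^{-l}-E_l\|<\varepsilon\quad\text{for }|l|\le H.\]
\end{lemma}

\begin{proof}
Let $m>n$. For $0\le i\le n$ rotate the pair $\xi_i,\xi_{m+i}$ through the angle $\pi i/2n$. This shows that the bilateral shift is within $O(1/n)$ of the direct sum of a bilateral shift and a unitary whose eigenvalues are the $m$th roots of $-1$. These roots together with $1$ can be matched within $O(1/m)$ with the $(m+1)$th roots of $-1$. Reversing the first step with $m+1$ in place of $m$, we get a basis $(\eta_j)$ of the required form whose shift is within $O(1/n)$ of $\Gamma$. Now take $n$ large.
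\end{proof}

\section{The Rokhlin property}
Let $\Omega(L,L')$ be the compact space of all subsets $\omega$ of $\Z$, unbounded in both directions, in which consecutive elements differ by at least $L$ and at most $L'$. It carries the translation action $(\alpha f)(\omega)=f(\omega+1)$. Let $g_h$ be the indicator function of the set of $\omega$ in which $0$ and $h$ are consecutive. Then
\begin{equation}\label{towers}
\sum_{h=L}^{L'}\sum_{i=0}^{h-1}\alpha^i(g_h)=1,\qquad\sum_h\alpha^h(g_h)=\sum_hg_h.
\end{equation}

\begin{definition}
An automorphism $\alpha$ of an AF-algebra $F$ has the \emph{Rokhlin property} if for each $L$ there are $L'$ and a unital equivariant $*$-homomorphism $C(\Omega(L,L'))\to\Cc(F)$.
\end{definition}

Such a homomorphism amounts to a projection $e\in\Cc(F)$ with commuting translates such that $e\alpha^i(e)=0$ for $0<i<L$ and $\prod_{0\le i<L'}(1-\alpha^i(e))=0$. The property is preserved by inner perturbations and by tensoring with $\Kk$ or with matrices.

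\begin{proposition}\label{rokhlin}
Let $(X,\sigma)$ be a system in which no periodic point is isolated in its orbit. Then the automorphism $\alpha$ of $F_\sigma$ has the Rokhlin property.
\end{proposition}

\begin{proof}
Fix $L\ge2$, and put $q=L!$ and $Q=\{x\mid\sigma^qx=x\}$. Away from $Q$ we use Lemma \ref{marker}. Near $Q$ we use Lemma \ref{berg}, with $\xi_*$ standing for a point which follows a periodic orbit, and $\xi_j$ for a point which makes one excursion from it, at the $j$th opportunity.

\emph{Step 1: the constants.} The graph which joins $x$ to $\sigma^ix$ for $0<i<L$ has bounded degree and has no loops outside $Q$. Hence there is $r$ such that each clopen set $Y$ disjoint from $Q$ is the support of a locally constant function $\kappa_Y:X\to\{0,\dots,r\}$ with
\[\kappa_Y(\sigma^ix)\ne\kappa_Y(x)\quad\text{for }x\in Y,\ 0<i<L.\]
Indeed, partition $Y$ into clopen sets without adjacent points, and go through these one at a time, giving each point the least colour not yet used by a neighbour. Apply Lemma \ref{marker} to the alphabet $\{0,\dots,r\}^3$, and put $N=R+L$ and $L'=2N+qL$.

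Given an even number $K$ and $\varepsilon>0$, we will find gauge invariant projections $e_0,\dots,e_K$ in $\Oo(X,\sigma)$ such that:
\begin{itemize}
\item[a)] $S_ae_i=e_{i+1}S_a$ for $a\in\Aa$ and $i<K$.
\item[b)] The matrix entry $e_i(x,x')$ is zero if $x$ and $x'$ are more than $\varepsilon$ apart.
\item[c)] There are commuting projections $e_i'$ on $\ell^2(X)$ with $\|e_i-e_i'\|\le\varepsilon$, such that $e_i'e_j'=0$ for $0<|i-j|<L$, and such that the product of $1-e_i'$ over any $L'$ consecutive indices is zero.
\end{itemize}
This suffices. As $K\to\infty$ and $\varepsilon\to0$, the projections $\sum_ie_iP_{i-K/2}$ form a central sequence in $F_\sigma$ by a) and b), and its class has the required properties by c).

\emph{Step 2: excursions.} Put $H=K+2N$. Since $\sigma$ restricts to a homeomorphism of $Q$, the map $\sigma^H$ is injective on a clopen neighbourhood $U$ of $Q$. Fix $\kappa_{X\setminus U}$, and let $s=(\sigma|_U)^{-1}$. Take $E_l$ from Lemma \ref{berg}, and choose $M_0$ so that $\xi_j=\eta_j$ for $j<-M_0$ and $\xi_j=\eta_{j+1}$ for $j>M_0$. Put $M=6q(M_0+H+1)$.

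Each $p\in Q$ is a limit of points $z\ne p$ with $\sigma^kz=p$ for some multiple $k$ of $q$. To see this, take $z_i\to p$ with $z_i\ne p$ and $\sigma^{k_i}z_i=p$, where the $k_i$ are congruent modulo $q$. Then compose $q$ of the local inverses of $\sigma^{k_i}$ which send $p$ to $z_i$, with rapidly increasing $i$. By compactness there are therefore a multiple $k$ of $q$ and a continuous section $\zeta$ of $\sigma^k$, defined near $Q$, such that $\zeta(p)\ne p$ for $p\in Q$ and $\zeta|_Q$ is as close to the identity as we like. (Different exponents are made equal by precomposing with powers of $s^q$.) Put $n=M+k$, and for $y$ near $Q$ put
\[x_*(y)=s^ny,\qquad x_j(y)=s^j\zeta s^{M-j}y\quad(0\le j\le M).\]
These are sections of $\sigma^n$, and
\begin{equation}\label{slide}
\sigma x_*(y)=x_*(\sigma y),\qquad\sigma x_j(y)=x_{j-1}(\sigma y)\quad(j\ge1).
\end{equation}
By choosing $\zeta$ close to the identity we arrange that, for $y$ near $Q$, these points lie in $U$ and are so close to each other that the following holds. They belong to the same sets $\sigma^{|\mu|}[\mu]$ for $|\mu|\le H+1$. Their images under $\sigma^i$, $i\le H$, and their preimages under $\sigma^{|\mu|}$ in any one $[\mu]$, $|\mu|\le H$, are within $\varepsilon$ of each other and are not separated by $\Aa$ or by $\kappa_{X\setminus U}$.

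For $p\in Q$ let $d(p)$ be the first time at which $\zeta(p)$ enters $Q$. It is the least $d$ with $\sigma^d\zeta(p)=\sigma^dp$. Two continuous sections of a local homeomorphism agree on a clopen set, so $d$ is locally constant, and $d\ge2$ because $\sigma$ is injective on $U$. For $y\in Q$ let $J(y)$ be the set of $j\in\Z$ for which the periodic sequence $(d(\sigma^{i+j-M}y))_{i\ge0}$ is lexicographically least, negative powers being taken in $Q$. This is an arithmetic progression whose difference divides $q$. It is locally constant in $y$, and $J(\sigma y)=J(y)-1$.

For $j\in J(y)\cap[0,M]$ the point $x_j(y)$ enters $Q$ at time $j+d$, with $d$ independent of $j$. So these points and $x_*(y)$ are distinct. Call the set of them $C(y)$. The same comparison of times shows that $\sigma x_0(y)\notin C(\sigma y)$ when $0\in J(y)$. Extend $J$ to a locally constant function near $Q$. All these statements then persist for $y$ in a neighbourhood $W$ of $Q$. Choose clopen neighbourhoods $W_0\subseteq W_1$ of $Q$ with $\sigma^iW_0\subseteq W_1$ and $s^iW_1\subseteq W$ for $0\le i\le H$, and put
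\[C=\bigcup_{y\in W_0}C(y),\qquad C'=(U\cap\sigma^{-n}W_0)\setminus C.\]
These sets are clopen, and $Q\subseteq C$. (If $Q$ is empty, take $U=W_0=\emptyset$.) Define
\[\kappa(x)=\bigl(\kappa_{X\setminus U}(x),\ \kappa_{X\setminus W_0}(\sigma^nx),\ \kappa_{C'}(x)\bigr).\]
Then $\kappa$ vanishes exactly on $C$, and
\begin{equation}\label{colour}
\kappa(x)=\kappa(\sigma^ix)\text{ with }0<i<L\quad\text{implies}\quad\kappa(x)=0.
\end{equation}

Define a gauge invariant projection $T$ as follows. If $y\in W_0$ and $M/2\in J(y)$, identify $J(y)$ with $\Z$, preserving the order and sending $M/2$ to $0$, and let $T$ act on $\ell^2(C(y))$ as the restriction of $E_0$. Elsewhere let $T$ be zero. For $0\le t\le H$ put $T_t=\sum_{|\mu|=t}S_\mu TS_\mu^*$. By the choice of $\zeta$ these are projections, and $S_aT_t=T_{t+1}S_a$ for $t<H$.

\emph{Step 3: blocks.} For $y\in W_1$ and $|\mu|=H$, consider the points of $[\mu]$ which $\sigma^H$ maps to $x_*(y)$ or to some $x_j(y)$ with $j\in J(y)\cap[M/3,2M/3]$. Call this set, when non-empty, a \emph{block}. Distinct blocks are disjoint.

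We claim that $\kappa\circ\sigma^t$ is constant on each block $\Bb$ for $0\le t\le H$. The first coordinate is constant by the choice of $\zeta$. The second is constant because $\sigma^{n+t}\Bb$ is the single point $y'=s^{H-t}y$. If $\sigma^t\Bb$ meets $U$, then it lies in $U$. Since $\sigma^{H-t}$ is injective on $U$, it then consists of $x_*(y')$ and the points $x_{j+H-t}(y')$, and so lies in $C$ if $y'\in W_0$. Thus $\sigma^t\Bb$ never meets $C'$, and the third coordinate is zero.

By (\ref{slide}) and the choice of $M$, a non-zero off-diagonal entry of $T_t$ joins two points of the same block. For a block $\Bb$, identify $J(y)$ with $\Z$ so that its largest element not exceeding $M/2$ becomes $0$. On $\ell^2(\Bb)$ the operator $T_t$ is zero unless $\sigma^t\Bb\subseteq C$ and $M/2-H+t\in J(y)$. In that case it is the restriction of $\Gamma^lE_0\Gamma^{-l}$, where $l\in[-H,0]$ corresponds to $M/2-H+t$. Let $T_t'$ be obtained from $T_t$ by replacing each such restriction by that of $E_l$. The $T_t'$ are commuting projections, and $\|T_t-T_t'\|\le\varepsilon$.

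Suppose that $\sigma^t\Bb\subseteq C$ for all $t$ in an interval. For these $t$ the non-zero restrictions of $T'_t$ to $\ell^2(\Bb)$ run cyclically through $E_0,\dots,E_{L-1}$, at times at most $q$ apart. So two at distinct times less than $L$ apart are orthogonal, and any $qL$ consecutive times give projections with supremum $1$. The same two statements hold on $\ell^2(\{x\})$ for a point $x$ in no block. For while $\sigma^tx$ stays in $C$ it has the form $x_{j-t}(\cdot)$ with $|j-t-M/2|>qM_0$, and on either side of $[-M_0,M_0]$ the projection $E_0$ selects every $L$th basis vector.

\emph{Step 4: the projections.} For $0\le i\le K$, let $Y_i$ be the set of $x$ for which position $N+i$ is marked in the sequence $(\kappa(\sigma^tx))_t$. Let $Z_i$ be the set of $x$ with $\sigma^tx\in C$ for $i\le t\le i+2N$. The indicator functions of these sets are constant on blocks. A constant word is not marked, so $Y_i\cap Z_j=\emptyset$ for $|i-j|\le L$. Hence
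\[e_i=1_{Y_i}+1_{Z_i}T_{N+i},\qquad e_i'=1_{Y_i}+1_{Z_i}T'_{N+i}\]
are projections. They satisfy a), b) and the orthogonality in c). Finally, suppose that $x\notin Y_i$ for $L'$ consecutive values of $i$. By Lemma \ref{marker} and (\ref{colour}), $\sigma^{N+i}x\in C$ for all of them. So $x\in Z_i$ for $L'-2N=qL$ consecutive values among them, and the last part of c) follows from Step 3.
\end{proof}

For an automorphism $\alpha$ of $F$, let $\pi$ be the regular representation of $F\rtimes_\alpha\Z$ on the Hilbert module $\ell^2(\Z)\otimes F$. Thus $\pi(x)$ is diagonal with entries $\alpha^{-j}(x)$, and $\pi(u)$ moves coordinate $j$ to $j+1$. Let $\chi_0$ be the projection onto the coordinates $j\le0$.

\begin{proposition}\label{rr0}
Let $\alpha$ be an automorphism of an AF-algebra $F$ with the Rokhlin property. Then $A=F\rtimes_\alpha\Z$ has real rank zero, and $V(F)\to V(A)$ is surjective.
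\end{proposition}

\begin{proof}
Let $a=\sum x_ku^k$ be a self-adjoint finite sum with $x_k\in F$, and let $\varepsilon>0$. By Theorem \ref{lin} b), $a_+=(1-\chi_0)\pi(a)(1-\chi_0)$ can be approximated by a self-adjoint multiplier of $(1-\chi_0)(\Kk\otimes F)(1-\chi_0)$ with finite spectrum. The hereditary subalgebras defined by its spectral projections have approximate units of projections. Adding these, we obtain a projection $r\le1-\chi_0$ in $\Kk\otimes F$ which almost commutes with $a_+$ and is almost a left unit for $(1-\chi_0)\pi(a)\chi_0\in\Kk\otimes F$. We may take $r$ to be a finite matrix. Thus, with $\chi=\chi_0+r$, we can arrange that the finite matrix
\[c=(1-\chi)\pi(a)\chi\]
has norm less than $\varepsilon$.

The automorphism $\lambda=\Ad(\pi(u))\circ(\mathrm{id}\otimes\alpha^{-1})$ of $M(\Kk\otimes F)$ fixes $\pi(A)$. Take $L$ large compared with the supports of $r$ and $c$ and the band width of $\pi(a)$, and let $\Omega=\Omega(L,L')$ be given by the Rokhlin property. For $L\le h\le L'$, $Q_h=\lambda^h(\chi)-\chi$ is a projection. For $\omega\in\Omega$ we have
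\begin{equation}\label{cut}
\pi(a)=\sum\lambda^m(Q_h\pi(a)Q_h)+\sum_{m\in\omega}\lambda^m(c+c^*),
\end{equation}
where the first sum runs over the pairs $m,m+h$ of consecutive elements of $\omega$. The projections $\lambda^m(Q_h)$ which occur are mutually orthogonal. The terms of the second sum have orthogonal supports, so its norm is less than $\varepsilon$.

Put $\widehat A=(C(\Omega)\otimes F)\rtimes\Z\supseteq A$. The regular representations $\pi_\omega$ at the points of $\Omega$ form a faithful family, and each restricts to $\pi$ on $A$. For $y=(y_{ij})$ in the AF-algebra $Q_h(\Kk\otimes F)Q_h$ put
\[\rho_h(y)=\sum_{i,j}u^i(g_h\otimes y_{ij})u^{-j}\in\widehat A.\]
Then $\pi_\omega(\rho_h(y))=\sum\lambda^m(y)$, summed over those $m$ for which $m,m+h$ are consecutive in $\omega$. Hence the $\rho_h$ are $*$-homomorphisms with orthogonal ranges. By (\ref{cut}), $a$ is within $\varepsilon$ of a real linear combination of mutually orthogonal projections of the form $\rho_h(p)$. Moreover the row $v$ with entries $v_j=\sum_iu^i(g_h\otimes p_{ij})$ satisfies $vv^*=\rho_h(p)$ and $v^*v=g_h\otimes p$, as one sees by applying $\pi_\omega$.

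The Rokhlin property gives a $*$-homomorphism $\widehat A\to A_\infty$ which is the inclusion on $A$ and maps $C(\Omega)\otimes F$ into $F_\infty$. Orthogonal projections and equivalences between projections lift from sequence algebras. So $a$ is within $\varepsilon$ of a real linear combination of orthogonal projections in $A$ whose classes come from $V(F)$. This proves that $A$ has real rank zero. Surjectivity follows by approximating a projection in this way, after replacing $F$ by $M_n(F)$.
\end{proof}

\begin{corollary}\label{char}
For a system $(X,\sigma)$ the following are equivalent:
\begin{itemize}
\item[a)] $\Oo(X,\sigma)$ has real rank zero.
\item[b)] No periodic point is isolated in its orbit.
\item[c)] The automorphism $\alpha$ of $F_\sigma$ has the Rokhlin property.
\end{itemize}
\end{corollary}

\begin{proof}
A periodic point which is isolated in its orbit is isolated in the closure of that orbit. It defines a corner isomorphic to $C(\T)$ in the corresponding quotient of $\Oo(X,\sigma)$. So a) implies b). The other implications follow from Propositions \ref{rokhlin} and \ref{rr0} and from (\ref{takai}).
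\end{proof}

\begin{example}
Condition b) holds for $\widetilde X_\Lambda$ if $\Lambda$ has no periodic points, and also if $\Oo_\Lambda$ is simple. For a homeomorphism it means aperiodicity. For a sofic shift it is Cuntz's condition (II) for the left Krieger cover graph. It fails for the even shift, where the vertex $\{0^\infty\}$ has exactly one first return path.
\end{example}

\section{The invariant}
\begin{definition}
For a $C^*$-algebra $B$, let $\Pi(B)$ be the groupoid whose objects are the projections in matrix algebras over $B$, and whose morphisms $p\to q$ are the homotopy classes of matrices $v$ over $B$ with $v^*v=p$ and $vv^*=q$. Direct sum makes it a symmetric monoidal groupoid.
\end{definition}

From now on functors and equivalences are symmetric monoidal, and natural isomorphisms are monoidal. The isomorphism classes of objects of $\Pi(B)$ form $V(B)$. For an AF-algebra $F$ there is at most one morphism between any two objects, so $\Pi(F)$ is equivalent to the monoid $K_0(F)_+$.

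\begin{definition}
Let $D$ be a dimension group with an order automorphism $\delta$. For $a\in D_+$ let $\langle a\rangle$ be the order ideal generated by $\{\delta^ka\mid k\in\Z\}$. The objects of $\Pi(D,\delta)$ are the elements of $D_+$, and a morphism $a\to b$ is an element $h$ with
\[h\in\langle a\rangle=\langle b\rangle,\qquad a-b=h-\delta h.\]
Both composition and the monoidal operation are given by addition.
\end{definition}

\begin{example}
For an irreducible shift of finite type, $\langle a\rangle=D$ whenever $a\ne0$, and the automorphism groups and isomorphism classes of non-zero objects are described by the kernel and cokernel of $1-\delta$. In general $\Pi(D,\delta)$ records the complex $1-\delta:\langle a\rangle\to\langle a\rangle$ for all $a$ at once, together with the order.
\end{example}

If $0\le x\le a$, then $x$ is a morphism $a\to a-x+\delta x$. We call such a morphism \emph{elementary}.

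\begin{lemma}\label{elementary}
Every morphism of $\Pi(D,\delta)$ is a composite of elementary morphisms and their inverses.
\end{lemma}

\begin{proof}
Put $\Sigma_n=1+\delta+\dots+\delta^{n-1}$, and let $h:a\to b$ be a morphism. We first show that
\begin{equation}\label{bound}
h\le\Sigma_na\quad\text{for large }n.
\end{equation}
Choose $N$ with $h\le N\sum_{|k|<N}\delta^ka$ and $h\le N\sum_{|k|<N}\delta^kb$. Since $\Sigma_m(a-b)=h-\delta^mh$, we have
\[\Sigma_na-h=\sum_{0\le k<m}\delta^kb+\sum_{m\le k<n}\delta^ka-\delta^mh\qquad(0\le m\le n).\]
Add these identities for $N\le m\le n-N$. Estimate $\delta^mh$ by translates of $b$ when $m\le n/2$, and by translates of $a$ otherwise. Each translate used in these estimates is needed with total coefficient at most $2N^2$, and it occurs in the positive sums at least $n/2-2N$ times. So for large $n$ a positive multiple of $\Sigma_na-h$ is positive. As $D$ is unperforated, (\ref{bound}) follows.

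Applied to $-h:b\to a$, (\ref{bound}) gives $h+\Sigma_nb\ge0$ for some $n$. The morphism $\Sigma_nb:b\to\delta^nb$ is a composite of elementary morphisms. Composing with it, we may assume that $h\ge0$. We now use induction on a number $n$ with $0\le h\le\Sigma_na$, the case $n=0$ being trivial. We have
\[h-\Sigma_{n-1}a\le\delta^{n-1}a,\qquad h-\Sigma_{n-1}a=\delta^{n-1}h-\Sigma_{n-1}b\le\delta^{n-1}h.\]
By Riesz interpolation there is $x$ which lies above $0$ and $\delta^{1-n}(h-\Sigma_{n-1}a)$, and below $a$ and $h$. Put $a'=a-x+\delta x$. Then $h$ is the composite of the elementary morphism $x$ and of $h-x:a'\to b$, and
\[0\le h-x\le\Sigma_{n-1}a-x+\delta^{n-1}x=\Sigma_{n-1}a'.\qedhere\]
\end{proof}

\begin{proposition}\label{compute}
Let $A=F\rtimes_\alpha\Z$ be as in Proposition \ref{rr0}, and put $D=K_0(F)$ and $\delta=K_0(\alpha)$.
\begin{itemize}
\item[a)] $\Pi(A)$ is equivalent to $\Pi(D,\delta)$, with a projection $p$ over $F$ corresponding to $[p]$.
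\item[b)] The morphisms of $\Pi(A)$ between projections over $F$ are generated, under composition, inversion and direct sum, by the morphisms of $\Pi(F)$ and the morphisms $up:p\to\alpha(p)$.
\end{itemize}
\end{proposition}

\begin{proof}
By Proposition \ref{rr0} it is enough to consider projections over $F$. Let $v:p\to q$ be a partial isometry over $A$ between two of them. Then $p$ and $q$ generate the same ideal $J\rtimes\Z$, where $J$ is the ideal of $F$ with $K_0(J)=\langle[p]\rangle=\langle[q]\rangle$. The projection $\chi_0$ commutes with $\pi(p)$ and $\pi(q)$, and it commutes with $\pi(v)$ modulo $\Kk\otimes J$. So $\chi_0\pi(v)\chi_0$ is a Fredholm operator between the Hilbert $J$-modules defined by $\chi_0\pi(p)$ and $\chi_0\pi(q)$. Let $\ind v\in K_0(J)\subseteq D$ be its index. It is homotopy invariant and additive under composition and direct sum. It vanishes if $v$ has entries in $F$, and $\ind(up)=[p]$.

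An elementary morphism is thus the index of a partial isometry $p'\oplus up''$. By Lemma \ref{elementary}, every morphism $[p]\to[q]$ of $\Pi(D,\delta)$ is the index of a partial isometry $p\to q$ generated as in b).

Since $K_1(J)=0$, the Pimsner-Voiculescu sequence \cite{PV} reads
\[0\to K_1(J\rtimes\Z)\to K_0(J)\xrightarrow{1-\delta}K_0(J)\to K_0(J\rtimes\Z)\to0,\]
and on unitaries its first map is $\ind$, up to sign. For $v$ as above it shows that there is a morphism $[p]\to[q]$. Let $v_0:p\to q$ have this morphism as its index. Then $\ind v-\ind v_0=\ind(v_0^*v)$ lies in the kernel of $1-\delta$ on $K_0(J)$, so $\ind v$ is also a morphism $[p]\to[q]$. Hence $\ind$ is a full functor, and it is surjective on objects. If $\ind v=\ind v'$, then $v^*v'$ has trivial class in $K_1(J\rtimes\Z)$, which is $K_1$ of the corner defined by $p$. By Theorem \ref{lin} a), $v$ and $v'$ are homotopic. This proves both statements.
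\end{proof}

In particular, if $\Oo(X,\sigma)$ has real rank zero, then
\begin{equation}\label{type}
V(\Oo(X,\sigma))=C(X,\Z_+)/\!\sim,
\end{equation}
where $\sim$ is the congruence generated by $f\sim\Ll f$.

\section{The isomorphism}
Until Theorem \ref{main}, $F$ is a stable AF-algebra, $\alpha$ has the Rokhlin property, $A=F\rtimes_\alpha\Z$, and $B$ is a separable stable $C^*$-algebra of real rank zero. Let $F_1\subseteq F_2\subseteq\cdots$ be finite dimensional subalgebras of $F$ with dense union and with units $1_n$. Two such unions are conjugate by a unitary in the unitization (Theorem III.3.5 of \cite{Da}). After an inner perturbation of $\alpha$ we may therefore assume that $\alpha(\bigcup F_n)=\bigcup F_n$. Since $B$ is stable, every partial isometry in $B$ extends to a unitary in $M(B)$.

Let $\phi,\phi'$ be $*$-homomorphisms into $B$ defined on $F_n$. An \emph{intertwiner} from $\phi$ to $\phi'$ on $F_n$ is an element $v\in B$ with $v^*v=\phi(1_n)$ and $v\phi(x)v^*=\phi'(x)$ for $x\in F_n$. Two intertwiners $v,v'$ are \emph{homotopic} if $v\phi(p)$ and $v'\phi(p)$ are the same morphism of $\Pi(B)$ for each projection $p\in F_n$.

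\begin{lemma}\label{stability}
Let $\phi:F\to B$ be a $*$-homomorphism. For all $m$ and $\varepsilon>0$ there is $n\ge m$ with the following property. If $v,v'$ are homotopic intertwiners from $\phi$ to $\phi\circ\alpha$ on $F_n$, then there is a path $(z_t)_{0\le t\le1}$ of unitaries in $M(B)$ with $z_0=1$ such that
\[\|[z_t,\phi(x)]\|<\varepsilon,\qquad\|z_1v\phi(x)z_1^*-v'\phi(x)\|<\varepsilon\]
for all $t$ and all contractions $x\in F_m$.
\end{lemma}

\begin{proof}
Otherwise there is a counterexample $v_n,v_n'$ for each $n\ge m$. Let $v,v'\in B_\infty$ be the classes of these sequences. Both $v^*v$ and $vv^*$ represent the unit of $\Cc(\phi)$, and $\beta=\Ad v$ is an automorphism of $\Cc(\phi)$. The elements $w_h=(v')^h(v^*)^h$ are unitaries in $\Cc(\phi)$, with $w_0=1$ and $w_{h+1}=w_1\beta(w_h)$. Choose $L>4/\varepsilon$, and let $L'$ be given by the Rokhlin property.

Fix $l$ and $h\le L'$. For large $n$ the element $(v_n')^h(v_n^*)^h\phi(1_l)$ is a unitary in the commutant of $\phi(F_l)$ in $\phi(1_l)B\phi(1_l)$. This commutant is a direct sum of corners $\phi(p)B\phi(p)$, with $p$ minimal in $F_l$. The unitary is homotopic to the unit in each corner, because $v_n$ and $v_n'$ are homotopic. Apply Theorem \ref{lin} a), and let $l=l(n)\le n$ tend slowly to infinity. We get $4$-Lipschitz paths $y_h$ of unitaries in $\Cc(\phi)$, with $y_h(0)=1$ and $y_h(1)=w_h$, whose $n$th components commute with $\phi(F_{l(n)})$.

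Represent the images in $\Cc(F)$ of the functions $g_h$ by sequences in $\bigcup F_l$. Reindex these, repeating terms, so that the $n$th terms and their images under $\alpha^j$, $|j|\le2L'$, lie in $F_{l(n)}$. Applying $\phi$ we get projections $e_h\in\Cc(\phi)$ which satisfy (\ref{towers}) with respect to $\beta$, and such that $\beta^i(e_h)$ commutes with $\beta^j(y_{h'}(t))$ for $|i|,|j|\le L'$. Put
\[z_{h,i}=w_i\,\beta^{i-h}(y_h(i/h))^*,\qquad z=\sum_{h=L}^{L'}\sum_{i=0}^{h-1}z_{h,i}\,\beta^i(e_h).\]
We have $z_{h,0}=z_{h,h}=1$ and $\|w_1\beta(z_{h,i})-z_{h,i+1}\|\le4/L$. By (\ref{towers}), $z$ is a unitary and $\|w_1-z\beta(z)^*\|\le4/L$.

The paths $y_i(t)\beta^{i-h}(y_h(ti/h))^*$ show that $z$ is connected to $1$. So $z$ lifts to a finite product $\tilde z=\prod_j\exp(ib_j)$ with $b_j$ self-adjoint in $B_\infty\cap\phi(F)'$. For $x\in F$ we get
\[\|\tilde zv\phi(x)\tilde z^*-v'\phi(x)\|=\|(z\beta(z)^*-w_1)\phi(\alpha(x))v\|\le4\|x\|/L.\]
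For large $n$, the $n$th component of the path $\prod_j\exp(itb_j)$ now contradicts the choice of $v_n,v_n'$.
\end{proof}

Fix a functor $\Theta:\Pi(A)\to\Pi(B)$. Let $E$ be $F$ or one of the $F_n$. A \emph{marking} of a $*$-homomorphism $\phi:E\to B$ is a natural isomorphism $\nu_p:\Theta(p)\to\phi(p)$ of functors on $\Pi(E)$. The monoid $K_0(F_n)_+$ is free. Hence a marking on $F_n$ can be prescribed arbitrarily on one minimal projection in each simple summand, and it is determined by these values.

Given marked homomorphisms $(\phi,\nu)$ and $(\phi',\nu')$ on $F_n$, there is an intertwiner $v$ with
\[[v\phi(p)]\circ\nu_p=\nu_p'\quad\text{for all projections }p\in F_n.\]
Indeed, on a summand with matrix units $f_{ij}$ take $\sum_i\phi'(f_{i1})v_1\phi(f_{1i})$, where $v_1$ represents $\nu'_{f_{11}}\circ\nu_{f_{11}}^{-1}$. We call such an intertwiner \emph{marked}. Any two marked intertwiners are homotopic.

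\begin{proposition}\label{exist}
For each functor $\Theta:\Pi(A)\to\Pi(B)$ there is a $*$-homomorphism $\psi:A\to B$ such that $\Pi(\psi)$ is naturally isomorphic to $\Theta$.
\end{proposition}

\begin{proof}
As $B$ is stable, each $F_n$ has a marked homomorphism into $B$. A given one extends to $F_{n+1}$: take any marked homomorphism on $F_{n+1}$, and conjugate it and its marking by a unitary which extends a marked intertwiner on $F_n$. In the limit we get a marked homomorphism $(\phi,\nu)$ on $F$. The morphisms $\nu_{\alpha(p)}\circ\Theta(up)$ form a marking of $\phi\circ\alpha$.

Let $n_1<n_2<\cdots$ be given by Lemma \ref{stability} for $m=k$ and $\varepsilon=2^{-k}$, and let $v_k$ be a marked intertwiner from $\phi$ to $\phi\circ\alpha$ on $F_{n_k}$. Apply the lemma to $v_{k+1}\phi(1_{n_k})$ and $v_k$, call the endpoint of the resulting path $z^{(k)}$, and put $Z_k=z^{(1)}\cdots z^{(k-1)}$. Then the limits
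\[\psi(x)=\lim_kZ_k\phi(x)Z_k^*,\qquad\psi_1(x)=\lim_kZ_kv_k\phi(x)Z_k^*\]
exist for $x\in\bigcup F_n$, and so for all $x\in F$. The first is a $*$-homomorphism, and
\begin{gather*}
\psi_1(x)^*\psi_1(y)=\psi(x^*y),\qquad\psi_1(x)\psi_1(y)^*=\psi(\alpha(xy^*)),\\
\psi_1(xy)=\psi_1(x)\psi(y)=\psi(\alpha(x))\psi_1(y).
\end{gather*}
Thus $\psi_1$ defines a unitary multiplier of the hereditary subalgebra generated by $\psi(F)$, and this multiplier implements $\alpha$. So $\psi$ extends to $A$ with $\psi(ux)=\psi_1(x)$.

For a projection $p$ over $F$ and large $k$, the polar part of $\psi(p)Z_k\phi(p)$ is a morphism $c_p:\phi(p)\to\psi(p)$. It is independent of large $k$, because $z^{(k)}$ is joined to $1$ by unitaries which almost commute with $\phi(p)$. Close partial isometries between the same projections are homotopic. The two limits therefore show that $c$ is a natural isomorphism on $\Pi(F)$, and that $c_{\alpha(p)}\circ[v_k\phi(p)]=[\psi(up)]\circ c_p$ for $p$ over $F_{n_k}$. As $v_k$ is marked, $c\circ\nu$ is a marking of $\psi|_F$ which is also natural with respect to the morphisms $up$. By Proposition \ref{compute} b) it is natural with respect to all morphisms between projections over $F$, and by Proposition \ref{rr0} it extends to $\Pi(A)$.
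\end{proof}

\begin{proposition}\label{unique}
Let $\psi,\psi':A\to B$ be $*$-homomorphisms such that $\Pi(\psi)$ and $\Pi(\psi')$ are naturally isomorphic. Then $\psi$ and $\psi'$ are approximately unitarily equivalent.
\end{proposition}

\begin{proof}
Take $\Theta=\Pi(\psi)$. Mark $\psi|_F$ by the identity and $\psi'|_F$ by the given isomorphism. Given $m$ and $\varepsilon$, take $n$ from Lemma \ref{stability} for $\psi|_F$, and choose $n'$ with $F_n\cup\alpha(F_n)\subseteq F_{n'}$. Conjugating $\psi'$ by a unitary which extends a marked intertwiner, we may assume that the two homomorphisms and their markings agree on $F_{n'}$. Naturality with respect to the morphisms $up$ then says that $\psi(u1_n)$ and $\psi'(u1_n)$ are homotopic intertwiners on $F_n$. By the lemma there is a unitary $z$ such that $\Ad z\circ\psi$ and $\psi'$ differ by less than $\varepsilon$ at $x$ and $ux$, for every contraction $x\in F_m$. As $m$ varies, these elements generate $A$.
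\end{proof}

\begin{theorem}\label{main}
Let $(X,\sigma)$ and $(Y,\tau)$ be systems whose $C^*$-algebras have real rank zero. Then the following are equivalent:
\begin{itemize}
\item[a)] $\Oo(X,\sigma)\otimes\Kk\cong\Oo(Y,\tau)\otimes\Kk$.
\item[b)] $\Pi(\Oo(X,\sigma))$ and $\Pi(\Oo(Y,\tau))$ are equivalent.
\item[c)] $\Pi(D_\sigma,\delta)$ and $\Pi(D_\tau,\delta)$ are equivalent.
\end{itemize}
The algebras themselves are isomorphic if and only if the equivalence can be chosen to preserve the isomorphism class of $1$. This applies in particular to all Matsumoto algebras of real rank zero, and to $C(X)\rtimes\Z$ for all aperiodic homeomorphisms.

More generally, two crossed products of AF-algebras by automorphisms with the Rokhlin property are stably isomorphic if and only if their groupoids $\Pi$ are equivalent.
\end{theorem}

\begin{proof}
By Corollary \ref{char} and (\ref{takai}), the stabilized algebras are crossed products of stable AF-algebras by automorphisms with the Rokhlin property. Proposition \ref{compute} shows that b) and c) are equivalent. Stabilization does not change $\Pi$ up to equivalence, so a) implies b).

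Let $A$ and $B$ be any two such crossed products. They have real rank zero by Proposition \ref{rr0}. Let $\Theta:\Pi(A)\to\Pi(B)$ be an equivalence. By Proposition \ref{exist}, $\Theta$ and a quasi-inverse are induced by $*$-homomorphisms $\psi:A\to B$ and $\psi':B\to A$. By Proposition \ref{unique}, $\psi'\circ\psi$ and $\psi\circ\psi'$ are approximately unitarily equivalent to the identity maps. Elliott's intertwining argument (Corollary 2.3.4 of \cite{R3}) then gives an isomorphism $A\to B$ which is approximately unitarily equivalent to $\psi$. It acts on $V(A)$ as $\Theta$ does. So if $\Theta$ preserves the class of $1$, the corners defined by the two units are isomorphic. The converse is clear.
\end{proof}

We end with two classes for which the semigroup (\ref{type}) is already a complete invariant.

\begin{corollary}
Let $\Lambda$ and $\Lambda'$ be subshifts whose $C^*$-algebras have real rank zero and trivial $K_1$. Then $\Oo_\Lambda\cong\Oo_{\Lambda'}$ if and only if
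\[(V(\Oo_\Lambda),[1])\cong(V(\Oo_{\Lambda'}),[1]).\]
Every infinite minimal subshift of entropy zero satisfies these hypotheses.
\end{corollary}

\begin{proof}
We have $K_1=\ker(1-\delta)\cong\ker(1-\Ll)$. If this group is trivial, then $\Pi(D,\delta)$ has no non-trivial automorphisms and is equivalent to the monoid $V$. This gives the first statement.

Let $\Lambda$ be infinite, minimal and of entropy zero. It has no periodic points, so $\Oo_\Lambda$ has real rank zero. Call a word $w$ of length $l$ an \emph{$l$-past} of $x$ if $wx\in X_\Lambda$. By the construction of the cover \cite{BC}, an element of $\ker(1-\Ll)$ is a function $h:X_\Lambda\to\Z$ such that
\begin{equation}\label{harmonic}
h(x)=\sum_{ax\in X_\Lambda}h(ax),
\end{equation}
and such that, for some $k\le l$, $h(x)$ depends only on the first $k$ letters of $x$ and the set of $l$-pasts of $\sigma^kx$.

For each $n$ some point has a unique $n$-past, since otherwise there would be at least $2^m$ words of length $mn$ for all $m$. A subword of a unique past is again a unique past of some point. By minimality, every word of $\Lambda$ is therefore a unique past. Let $G$ be the non-empty open set of those $x$ for which $\sigma^kx$ has a unique $l$-past $w$. On $G$ we have $h(x)=h_0(w)$ for a function $h_0$. Applying (\ref{harmonic}) where the $(l+1)$-past is unique, we see that $h_0$ takes the same value on the first and the last $l$ letters of each word of length $l+1$. So $h$ is a constant $c$ on $G$.

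Every sufficiently long orbit segment meets $G$. Iterating (\ref{harmonic}) until $G$ is reached, we find that each value of $h$ is a positive integer multiple of $c$. If $c\ne0$, then $h/c$ is non-decreasing along forward orbits, all of which meet $G$. So $h=c$ everywhere, and (\ref{harmonic}) shows that $\sigma$ is injective on $X_\Lambda$. This is impossible for an infinite one-sided subshift. Hence $h=0$.
\end{proof}

\begin{corollary}
Let $(X,\sigma)$ and $(Y,\tau)$ be aperiodic homeomorphisms of Cantor sets without non-trivial invariant clopen subsets, for instance transitive ones. Then $C(X)\rtimes\Z\cong C(Y)\rtimes\Z$ if and only if the semigroups (\ref{type}) are isomorphic by a map which preserves $[1]$.
\end{corollary}

\begin{proof}
We show that $V=V(C(X)\rtimes\Z)$ determines $\Pi=\Pi(C(X,\Z),\delta)$, compatibly with isomorphism classes of objects. Write $\partial=1-\delta$. The order ideals of $V$ correspond to the invariant open sets $U$, and their Grothendieck groups are $K(U)=C_c(U,\Z)/\partial C_c(U,\Z)$. The kernel of $\partial$ consists of the constants, so $\partial$ is injective on $C_c(U,\Z)$ for $U\ne X$. The number of minimal sets is the number of maximal order ideals of $V$.

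Suppose that there is only one minimal set, and choose $x_0$ in it. Then $f\mapsto[f]$, $h\mapsto h(x_0)$ is an equivalence from $\Pi$ to the groupoid whose objects are the elements of $V$ and whose only non-identity morphisms come from a copy of $\Z$ at each order unit.

Otherwise $X=U_0\cup U_1$ for proper invariant open sets $U_0,U_1$, with order ideals $V_0,V_1$. Define a groupoid $\Pi'$ with objects $V_0\times V_1$ as follows. There are morphisms $(a_0,a_1)\to(b_0,b_1)$ only if $a_0+a_1$ and $b_0+b_1$ generate the same order ideal, belonging to $U$ say. They are then the elements of $K(U\cap U_0\cap U_1)$ which map to $a_0-b_0$ in $K(U\cap U_0)$ and to $b_1-a_1$ in $K(U\cap U_1)$. All operations are given by addition. Thus $\Pi'$ depends only on $(V,V_0,V_1)$.

Up to equivalence, we may take the objects of $\Pi$ to be the pairs $(f_0,f_1)$ with $f_i\in C_c(U_i,\Z_+)$, each standing for its sum. Write a morphism $h:(f_0,f_1)\to(f_0',f_1')$ as $h_0+h_1$ with $h_i\in C_c(U\cap U_i,\Z)$, and send it to the class of
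\[f_0-f_0'-\partial h_0=f_1'-f_1+\partial h_1\in C_c(U\cap U_0\cap U_1,\Z).\]
This class does not depend on the decomposition, and we get a functor $\Pi\to\Pi'$ which is full and surjective on objects by construction. If $h$ and $h'$ have the same image, then $\partial(h_0'-h_0)=\partial k=\partial(h_1-h_1')$ for some $k$ supported in $U_0\cap U_1$. Injectivity of $\partial$ gives $h_0'-h_0=k=h_1-h_1'$, so $h=h'$. Hence $\Pi$ is equivalent to $\Pi'$, and Theorem \ref{main} applies.
\end{proof}

\end{document}
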